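\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\CIc}{C^\infty_{\rm c}}
\DeclareMathOperator{\ind}{ind}

\title{Forced waves in right-angled aquaria}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We diagonalize the Poincar\'e operator of internal waves in every simply
connected polygon with horizontal and vertical sides. The modes carried by
periodic rays are complete, so the spectrum is pure point. Nevertheless, if the
polygon is not a rectangle, then at almost every frequency a generic smooth
periodic force makes the energy grow like $t^{\beta+o(1)}$, where
$\beta\in[\frac13,1)$ is a Lyapunov exponent of the Teichm\"uller flow. The
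limiting profile has Sobolev order exactly $1-\beta$ and is singular everywhere.
For every tank with one step $\beta=\frac13$, and for every tank with one thin
barrier $\beta=\frac12$.
\end{abstract}

\maketitle

\section{Introduction}

Two kinds of long time behaviour have been established for periodically forced
internal waves. The first is the formation of attractors. It was proved for a
pseudodifferential model with Morse--Smale dynamics by Colin de Verdi\`ere and
Saint-Raymond \cite{CS} and by Dyatlov and Zworski \cite{DZ}, and in planar
domains by Dyatlov, Wang and Zworski \cite{DWZ}; see J\'ez\'equel--Wang
\cite{JW} for the effect of viscosity. In that regime the spectrum is absolutely
continuous, the energy typically grows linearly, and the stream function develops
a profile in $H^{\frac12-}$ which is singular on finitely many closed rays. The
second kind was found by Li \cite{Li} and Colin de Verdi\`ere--Li \cite{CL}: when
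the rays induce a circle diffeomorphism with Diophantine rotation number, the
energy stays bounded.

Behind both lies an older question, studied by Aleksandryan \cite{Al}, Greenspan
\cite{Gr} and Ralston \cite{Ra}: what is the spectrum of a given container, and
in particular, are its modes complete? The planar domains for which we know a
positive answer in the literature are ellipses, rectangles, and the pieces
obtained from them by symmetry. There the modes are polynomial or trigonometric;
see \cite{CL}, and \cite{CV} for ellipsoids.

In this paper we determine the spectrum, and the response to forcing at almost
every frequency, for all simply connected tanks with horizontal and vertical
walls. Variables do not separate in such tanks, and the ray dynamics is an
interval exchange which is ergodic at almost every frequency. We show that the
modes are always complete. We also show that forced waves behave in a third way:
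there is no attractor, and yet the energy grows like a fractional power of time.

The proofs rest on an exact formula, Lemma~\ref{l:poisson}. It expresses the
Poisson integral of the spectral measure as the $H^{-1}$ norm of the force on a
flat sphere moving along a Teichm\"uller geodesic. The operator behind the
formula is the partial isometry which Forni \cite{F97} introduced to solve
cohomological equations. The estimates in \S\ref{s:typical} adapt his treatment
\cite{F02} of the deviations of ergodic averages discovered by Zorich \cite{Zo}.
Right-angled billiards were studied as flat spheres by Athreya--Eskin--Zorich
\cite{AEZ}, and a Lyapunov exponent was identified with a rate of diffusion by
Delecroix--Hubert--Leli\`evre \cite{DHL}. The construction of modes from closed
rays goes back to John \cite{Jo} and \cite{Al}. Their completeness comes from a
Poincar\'e inequality which loses only a logarithm as the surface degenerates.

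\subsection{The main results}

The stream function of a uniformly stratified fluid in $\Omega\subset\RR^2$,
forced at a frequency $\lambda\in(0,1)$, solves
\begin{equation}\label{e:pde}
(\partial_t^2\Delta+\partial_{x_2}^2)u=f\cos\lambda t,\qquad
u|_{\partial\Omega}=0,\qquad u|_{t=0}=\partial_tu|_{t=0}=0,
\end{equation}
where $f\in\CIc(\Omega;\RR)$. Let $\Delta_\Omega$ be the Dirichlet Laplacian and
give $H^1_0(\Omega)$ the norm $\|\nabla u\|_{L^2}$. The \emph{Poincar\'e operator}
\[
P:=\Delta_\Omega^{-1}\partial_{x_2}^2:H^1_0(\Omega)\to H^1_0(\Omega),\qquad
\langle Pu,u\rangle=\|\partial_{x_2}u\|_{L^2}^2,
\]
is self-adjoint, $0\le P\le1$, and
\begin{equation}\label{e:sol}
u(t)=\frac{\cos\lambda t-\cos t\sqrt P}{P-\lambda^2}\,F,\qquad
F:=\Delta_\Omega^{-1}f.
\end{equation}
The energy, which is conserved in the absence of forcing, is
\[
\mathcal E(t):=\|\nabla\partial_tu(t)\|_{L^2}^2+\|\partial_{x_2}u(t)\|_{L^2}^2 .
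\]

Right-angled aquaria and bands $B=(\gamma_y)_{0<y<h_B}$ of periodic rays are
defined in \S\ref{s:ass}. The rays of a band have a common length $L_B$ and make
a common angle $\theta_B$ with the vertical. We write $\ind(\gamma,x)$ for the
winding number of a closed curve $\gamma$ around $x$.

\begin{theo}\label{t:1}
Let $\Omega$ be a right-angled aquarium. For each band $B$ and each
$a\in L^2(0,h_B)$ the function
\[
u_{B,a}(x):=L_B^{-\frac12}\int_0^{h_B}a(y)\ind(\gamma_y,x)\,dy
\]
lies in $H_0^1(\Omega)$ and satisfies $Pu_{B,a}=(\sin^2\theta_B)u_{B,a}$. The map
\[
\bigoplus_BL^2(0,h_B)\to H^1_0(\Omega),\qquad (a_B)\mapsto\sum_Bu_{B,a_B},
\]
is unitary. In particular, the spectrum of $P$ is pure point.
\end{theo}

For $0\le s\le1$ we denote by $H^s_\Omega$ the domain of
$(-\Delta_\Omega)^{s/2}$.

\begin{theo}\label{t:2}
Let $\Omega$ be a right-angled aquarium with $k$ vertices of angle
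$\frac{3\pi}2$ and $l$ vertices of angle $2\pi$, where $k+l\ge1$. There is a
number $\beta=\beta(\Omega)$ satisfying
\begin{equation}\label{e:beta}
\frac{k/3+l/2}{k+l}\le\beta<1,\qquad\text{with equality on the left if }k+l=1,
\end{equation}
for which the following holds. For almost every $\lambda\in(0,1)$ there is a
distribution $\mathcal D_\lambda$ on $\Omega$, vanishing on no nonempty open set,
such that for all $f\in\CIc(\Omega;\RR)$:
\begin{enumerate}
\item $\mathcal E(t)\le t^{\beta+o(1)}$ as $t\to\infty$, and
\[
u(t)=u_\infty\cos\lambda t+b(t).
\]
Here, for every $s<1-\beta$, $u_\infty\in H^s_\Omega$ and $b:\RR\to H^s_\Omega$
is almost periodic with no component at the frequency $\lambda$.
\item If $\mathcal D_\lambda(f)\ne0$, then
\begin{equation}\label{e:growth}
\lim_{t\to\infty}\frac{\log\mathcal E(t)}{\log t}=\beta .
\end{equation}
Moreover, $u_\infty\notin H^s_\Omega$ for $s>1-\beta$, and
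$\nabla u_\infty\notin L^2(W)$ for every nonempty open set $W\subset\Omega$.
\end{enumerate}
\end{theo}

The number $\beta$ is the second Lyapunov exponent of the Kontsevich--Zorich
cocycle over the orbit closure of the unfolding of $\Omega$; see
\S\ref{s:lyap}. When $k+l\ge2$ we do not compute it beyond \eqref{e:beta}. The
condition $\mathcal D_\lambda(f)\neq0$ is open and dense, and it can be met by a
force supported in any prescribed disc.

\subsection{Assumptions on $\Omega$}\label{s:ass}

A \emph{right-angled aquarium} is a bounded, connected and simply connected open
set $\Omega\subset\RR^2$ whose boundary is a finite union of horizontal and
vertical segments. There is no arithmetic condition on their lengths. Thin
barriers are allowed, and their two faces count as different sides. Accordingly
$\overline\Omega$ denotes the completion of $\Omega$ in the path metric. It is a
closed disc whose vertices have angles $\frac\pi2$, $\frac{3\pi}2$ or $2\pi$.
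With $k,l$ as above, there are $4+k+2l$ vertices of angle $\frac\pi2$. We have
$k=l=0$ only for rectangles. Tanks with slanted walls or with holes are not
treated here.

At horizontal and vertical walls the rays of \eqref{e:pde} reflect like ordinary
billiard trajectories. The rays of frequency $\lambda=\sin\theta$ make the angle
$\theta\in(0,\frac\pi2)$ with the vertical. A periodic ray which avoids the
vertices belongs to a maximal family of parallel periodic rays of the same
length. We call this family a \emph{band}, fix one of its two orientations, and
parametrize it by the transversal distance $y\in(0,h_B)$.

\subsection{Examples}

Let $0<a'<a$ and $0<b'<b$. The tank with a step,
\[
\Omega=\big((0,a)\times(0,b)\big)\setminus\big([a',a]\times[0,b']\big),
\]
has $k=1$, $l=0$. Whatever its dimensions, \eqref{e:growth} reads
$\mathcal E(t)=t^{1/3+o(1)}$, and the profile has Sobolev order $\frac23$.

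The tank with a thin barrier,
\[
\Omega=\big((0,a)\times(0,b)\big)\setminus\big(\{a'\}\times[0,b']\big),
\]
has $k=0$, $l=1$, so that $\mathcal E(t)=t^{1/2+o(1)}$. Its profile has the same
Sobolev order as that of an attractor, but its singular support is the whole
tank.

Finally, replace the slanted wall of a trapezoidal tank by a staircase. However
fine the steps are, the spectrum is pure point and $\beta\geq\frac13$.

\section{Geometric structure of the Poincar\'e operator}\label{s:geo}

For a rectangle Theorem~\ref{t:1} is a regrouping of the double sine series. We
assume from now on that $k+l\ge1$.

\subsection{Unfolding}

We refer to \cite{MT} for the basic properties of translation surfaces. Take four
copies of $\overline\Omega$, indexed by $(e_1,e_2)\in\{\pm1\}^2$, with coordinates
$(e_1x_1,e_2x_2)$. Glue the copy $(e_1,e_2)$ to $(-e_1,e_2)$ along the vertical
sides and to $(e_1,-e_2)$ along the horizontal sides. The result is a compact
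translation surface $M$ of genus $g=k+l+1$. Its set $\Sigma$ of cone points
consists of $k$ points of angle $6\pi$ and $2l$ points of angle $4\pi$. We write
$z=x_1+ix_2$ and $\partial_1,\partial_2$ in the translation charts, and we
rescale so that $M$ has area $1$.

The surface carries two commuting involutions,
\[
\iota:(e_1,e_2)\mapsto(-e_1,-e_2),\qquad R:(e_1,e_2)\mapsto(e_1,-e_2).
\]
We also write $R\psi=\psi\circ R$. The words \emph{even} and \emph{odd} always
refer to $\iota$. The quotient $S:=M/\iota$ is the double of $\overline\Omega$,
and hence a sphere. The quadratic differential $dz^2$ on $S$ has $4+k+2l$ simple
poles, $k$ simple zeros and $l$ double zeros.

The Dirichlet integral is conformally invariant and points have zero capacity.
So the space $H^1(M)$ of the flat metric is the usual Sobolev space of the
compact Riemann surface $M$, and $\CIc(M\setminus\Sigma)$ is dense in it. Below
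$\|\bullet\|$ is the norm in $L^2(M)$. Put
\[
\HH:=\Big\{\psi\in H^1(M):\ \psi\text{ is even},\ \int_M\psi=0\Big\},\qquad
\|\psi\|_\HH:=\|\nabla\psi\|.
\]
We extend a function $u$ on $\Omega$ to $M$ as $e_1e_2u$. Up to a constant factor
in the norm, this identifies
\begin{equation}\label{e:ident}
H_0^1(\Omega)\simeq\{\psi\in\HH:\ R\psi=-\psi\}.
\end{equation}

\subsection{A unitary operator}

For $\theta\in\RR$ put
\[
X=X_\theta:=-\sin\theta\,\partial_1+\cos\theta\,\partial_2,\qquad
Y=Y_\theta:=\cos\theta\,\partial_1+\sin\theta\,\partial_2 .
\]

\begin{lemm}\label{l:U}
The operators $\partial_\pm:=\partial_1\pm i\partial_2$ are unitary from $\HH$
onto the space of odd functions in $L^2(M)$. Write
$U:=\partial_-^{-1}\partial_+=e^{2i\Theta}$, with the spectral variable of
$\Theta$ in $\RR/\pi\ZZ$. Then $RUR=U^{-1}$ and, for $\psi\in\HH$,
\begin{equation}\label{e:XY}
\|X_\theta\psi\|^2=\langle\sin^2(\Theta-\theta)\psi,\psi\rangle_\HH,\qquad
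\|Y_\theta\psi\|^2=\langle\cos^2(\Theta-\theta)\psi,\psi\rangle_\HH .
\end{equation}
Under \eqref{e:ident}, $P$ is the restriction of $\sin^2\Theta$.
\end{lemm}

\begin{proof}
Integration by parts and density show that
$\int\partial_1\psi\,\overline{\partial_2\psi}$ is real for $\psi\in H^1(M)$.
Hence $\partial_\pm$ are isometries. Suppose that an odd $v\in L^2$ is orthogonal
to $\partial_-\HH$. By parity it is orthogonal to all of $\partial_-H^1(M)$, so
$v$ is holomorphic on $M\setminus\Sigma$. The form $v\,dz$ is invariant under
$\iota$. It descends to a square integrable holomorphic $1$-form on the sphere
$S$ with finitely many points removed. The singularities are removable, and
therefore $v=0$. Thus $\partial_-$ is onto, and by conjugation so is
$\partial_+$.

The relation $RUR=U^{-1}$ follows from $R\partial_\pm R=\partial_\mp$. Since
$Y\pm iX=e^{\mp i\theta}\partial_\pm$, we have
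\[
2iX=\partial_-(e^{-i\theta}U-e^{i\theta}),\qquad
2Y=\partial_-(e^{-i\theta}U+e^{i\theta}),
\]
which gives \eqref{e:XY}. Finally, $\sin^2\Theta$ commutes with $R$, and by
\eqref{e:XY} with $\theta=0$ its quadratic form is $\|\partial_2\psi\|^2$.
\end{proof}

\subsection{Modes carried by cylinders}

Straight lines of a fixed direction foliate $S$ away from the vertices. Let
$C\subset S$ be a maximal cylinder of closed leaves $\Gamma_y$, $0<y<h_C$, in the
direction $\pm X_\theta$. Each $\Gamma_y$ is a simple closed curve, so it
separates the sphere. Let $D_y$ be the side which contains the leaves of greater
height. For $a\in L^2(0,h_C)$ put
\[
\psi_{C,a}:=\int_0^{h_C}a(y)\,\mathbf 1_{D_y}\,dy .
\]
This function equals $\int_0^ya$ on $\Gamma_y$ and is constant on either side of
$C$. It is Lipschitz when $a$ is bounded. By approximation it lies in $H^1(S)$
in general, and
\begin{equation}\label{e:norm}
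\int_S|\nabla\psi_{C,a}|^2=L_C\|a\|_{L^2}^2,
\end{equation}
where $L_C$ is the length of the leaves. Lifting these functions to $M$ and
subtracting their means, we obtain a closed subspace $\HH_C\subset\HH$.

We call an $H^1$ function on a translation surface \emph{balanced} if, in each
cylinder of closed geodesics, its mean value is the same along all the closed
geodesics of that cylinder.

\begin{lemm}\label{l:cyl}
The spaces $\HH_C$ are mutually orthogonal, and $U=e^{2i\theta}$ on $\HH_C$ if
$C$ has the direction $\pm X_\theta$. Every element of
\[
\KK:=\Big(\bigoplus_C\HH_C\Big)^{\!\perp}\subset\HH
\]
is balanced on $M$.
\end{lemm}

\begin{proof}
We have $X_\theta\psi_{C,a}=0$, so $U=e^{2i\theta}$ on $\HH_C$ by \eqref{e:XY}.
This gives orthogonality for cylinders of different directions. Distinct
cylinders of the same direction are disjoint, and then orthogonality is clear.

Let $\psi\in\KK$, and let $m(y)$ be its mean along $\Gamma_y\subset C$.
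Orthogonality to $\psi_{C,a}$ says that $L_C\int m'(y)\overline{a(y)}\,dy=0$ for
all $a$, so $m$ is constant. Now take a cylinder of $M$. All but finitely many of
its closed geodesics avoid the fixed points of $\iota$ and project to closed
leaves of $S$. The mean of $\psi$ along them is therefore a continuous function
of the height which is locally constant outside a finite set. Hence it is
constant.
\end{proof}

\subsection{Spectral measures and the Teichm\"uller flow}

For $\tau\ge0$ let $M_{\theta,\tau}$ be the surface $M$ with the translation
structure in which $e^{-\tau}Y_\theta$ and $e^{\tau}X_\theta$ are the unit
horizontal and vertical vector fields. The curve $\tau\mapsto M_{\theta,\tau}$
is an orbit of the Teichm\"uller flow. The area measure, the space $H^1$ and the
class of balanced functions do not depend on $\theta,\tau$. The Dirichlet
integral of $M_{\theta,\tau}$ is
\[
D_{\theta,\tau}(\psi)=e^{2\tau}\|X_\theta\psi\|^2+e^{-2\tau}\|Y_\theta\psi\|^2 .
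\]

\begin{lemm}\label{l:poisson}
Let $f\in L^2(M)$, and define $F\in\HH$ by
$\langle F,\psi\rangle_\HH=-\int f\bar\psi$. Let $\HH'\subset\HH$ be a closed
subspace invariant under $U^{\pm1}$, and let $\sigma$ be the spectral measure of
$\Theta$ for the projection of $F$ onto $\HH'$. Then, with
$\epsilon=e^{-2\tau}$,
\begin{equation}\label{e:poisson}
\int_{\RR/\pi\ZZ}
\frac{\epsilon\,d\sigma(\phi)}{\epsilon^2\cos^2(\phi-\theta)+\sin^2(\phi-\theta)}
=\sup\Big\{\Big|\int_Mf\bar\psi\Big|^2:\ \psi\in\HH',\
D_{\theta,\tau}(\psi)\le1\Big\}.
\end{equation}
\end{lemm}

\begin{proof}
By \eqref{e:XY}, $D_{\theta,\tau}(\psi)=\langle A\psi,\psi\rangle_\HH$ where
$A=\epsilon^{-1}\sin^2(\Theta-\theta)+\epsilon\cos^2(\Theta-\theta)$. This
operator is positive and invertible, and it preserves $\HH'$. If $F'$ is the
projection of $F$, then both sides equal $\langle A^{-1}F',F'\rangle_\HH$.
\end{proof}

\section{Poincar\'e inequalities on degenerating surfaces}\label{s:poincare}

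A long thin cylinder makes the Poincar\'e constant of a translation surface
large. For balanced functions such cylinders cost almost nothing.

\begin{lemm}\label{l:poincare}
Let $N$ be a translation surface of area $1$ and genus $g\ge2$. Suppose that all
its saddle connections have length at least $\delta\in(0,\frac12]$. Then for
$\psi\in H^1(N)$ with mean zero,
\begin{align}
\|\psi\|&\le C\delta^{-2}\|\nabla\psi\|,\label{e:P1}\\
\|\psi\|&\le C\log(1/\delta)\,\|\nabla\psi\|
\quad\text{if $\psi$ is balanced},\label{e:P2}
\end{align}
where $C$ depends only on $g$.
\end{lemm}

\begin{proof}
Normalize $\|\nabla\psi\|=1$. Put $A:=1$ if $\psi$ is balanced and
$A:=\delta^{-1}$ otherwise. It suffices to find a constant $c$ with
$\|\psi-c\|\le CA\log(1/\delta)$. Let $r(p)$ be the distance from $p$ to the set
of cone points, and let $\pi_p:B(0,r(p))\to N$ be the exponential map. In charts
it is a translation, but it need not be injective.

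\smallskip\noindent
1. We claim that for each regular point $p$, with $r=r(p)$,
\begin{equation}\label{e:local}
r\le C/\delta,\qquad
\inf_c\ r^{-2}\int_{B(0,r/10)}|\psi\circ\pi_p-c|^2\le CA^2 .
\end{equation}
If $\pi_p$ is injective on $B(0,r/10)$, this follows from the bound on the area
and from the Poincar\'e inequality in a disc.

Otherwise $\pi_p(z+v)=\pi_p(z)$ for some $z,z+v\in B(0,r/10)$ with $v\ne0$. The
same identity then holds on the connected set $B(0,r)\cap B(-v,r)$. As
$|v|<r/5$, every line parallel to $v$ at distance less than $r/2$ from the origin
gives a closed geodesic. These geodesics lie in one maximal cylinder $Z$, of
circumference $L\le|v|$ and height at least $r$. The cylinder is embedded and its
boundary consists of saddle connections, so
\[
\delta\le L\le r/5,\qquad Lr\le1 .
\]
In particular $r\le1/\delta$. On $B(0,r/10)$ the map $\pi_p$ takes values in $Z$
and is at most $Cr/L$ to one. By the Poincar\'e inequality in a disc, the infimum
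in \eqref{e:local} is at most $Cr/L\le C\delta^{-2}$.

If $\psi$ is balanced, let $c$ be its mean along the closed geodesics of $Z$.
Wirtinger's inequality on each of them gives $\int_Z|\psi-c|^2\le L^2$. The
infimum in \eqref{e:local} is then at most $Cr^{-2}(r/L)L^2\le C$.

\smallskip\noindent
2. Let $\Psi(p)$ be the mean of $\psi\circ\pi_p$ over $B(0,r(p)/50)$. Suppose
that $q=\pi_p(z)$ with $|z|\le r(p)/50$. Then $|r(q)-r(p)|\le r(p)/50$ and
$\pi_q=\pi_p(z+\bullet)$. Both $\Psi(p)$ and $\Psi(q)$ are means of
$\psi\circ\pi_p$ over discs of radius comparable to $r(p)$ inside
$B(0,r(p)/10)$. By \eqref{e:local},
\begin{equation}\label{e:step}
|\Psi(p)-\Psi(q)|\le CA .
\end{equation}
Using \eqref{e:local} once more, we get
\[
r(p)^{-2}\int_{|z|<r(p)/50}|\psi-\Psi|^2(\pi_p(z))\,dz\le CA^2 .
\]
We integrate this in $p$ and change variables to $(q,w)=(\pi_p(z),-z)$. This map
is injective and preserves the product measure, and its image contains all
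$(q,w)$ with $|w|<r(q)/51$. It follows that
\begin{equation}\label{e:smooth}
\|\psi-\Psi\|\le CA .
\end{equation}

\smallskip\noindent
3. The $\delta/2$-neighbourhoods of the cone points are disjoint embedded cones.
For each cone point $Q$ fix a point $p_Q$ at distance $\delta/4$ from it. Let
$V_Q$ be the closed set of points having $Q$ as a nearest cone point. For
$p\in V_Q$, $p\neq Q$, take a shortest segment from $Q$ to $p$, and prolong it to
length $\delta/4$ if it is shorter. Along this segment $r$ equals the arclength
from $Q$. We can therefore go from $p$ to the circle of radius $\delta/4$ about
$Q$ in $C(1+|\log(r(p)/\delta)|)$ steps of the kind allowed in \eqref{e:step}.
Another $C$ steps along the circle lead to $p_Q$. Thus
\[
|\Psi(p)-\Psi(p_Q)|\le CA\big(\log(1/\delta)+|\log r(p)|\big),\qquad p\in V_Q .
\]
There are at most $2g-2$ sets $V_Q$, and they cover the connected surface $N$. A
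point lying in two of them satisfies $\delta/2\le r\le C/\delta$. Hence the last
estimate holds on all of $N$, with one constant $c$ in place of the numbers
$\Psi(p_Q)$.

The set $\{r<t\}$ has area at most $Ct^2$, and $r\le C/\delta$. So
$\|\log r\|\le C\log(1/\delta)$, and $\|\Psi-c\|\le CA\log(1/\delta)$. Together
with \eqref{e:smooth} this proves the lemma.
\end{proof}

\section{Completeness of the modes}\label{s:complete}

Let $\delta(\theta,\tau)$ be the smaller of $\frac12$ and the length of the
shortest saddle connection of $M_{\theta,\tau}$. The function $\log\delta$ is
$1$-Lipschitz in $\tau$, so
\begin{equation}\label{e:systole}
\delta(\theta,\tau)\ge ce^{-\tau}.
\end{equation}
Call $\theta$ \emph{divergent} if $\delta(\theta,\tau)\to0$ as $\tau\to\infty$.
We use two theorems of Masur \cite{Ma}, valid for every translation surface. The
second one, for divergence in a stratum as defined here, is also contained
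in \cite{AAE}.
\begin{itemize}
\item[(M1)] If $\theta$ is not divergent, then the flow of $X_\theta$ is ergodic
for the area measure.
\item[(M2)] The set of divergent $\theta$ has Hausdorff dimension at most
$\frac12$.
\end{itemize}

\begin{lemm}\label{l:complete}
We have $\HH=\bigoplus_C\HH_C$.
\end{lemm}

\begin{proof}
By Lemma~\ref{l:cyl} the space $\KK$ is invariant under $U^{\pm1}$. Fix
$f\in L^2(M)$ and apply Lemma~\ref{l:poisson} with $\HH'=\KK$. Denote the two
sides of \eqref{e:poisson} by $E(\theta,\tau)$. We have
\begin{equation}\label{e:interval}
\sigma([\theta-\epsilon,\theta+\epsilon])\le2\epsilon E(\theta,\tau),\qquad
\epsilon=e^{-2\tau}.
\end{equation}
We show that $\sigma=0$.

The elements of $\KK$ are balanced. By \eqref{e:P2} on $M_{\theta,\tau}$ and
by \eqref{e:systole}, $E(\theta,\tau)\le C(1+\tau)^2$ uniformly in $\theta$. So
$\sigma(I)\le C|I|\log^2(1/|I|)$ for all short intervals $I$. Consequently
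$\sigma$ vanishes on sets of Hausdorff dimension less than $1$. By (M2) it
vanishes on the set of divergent directions.

Now let $\theta$ be a direction which is not divergent. Choose $\tau_n\to\infty$
with $\delta(\theta,\tau_n)\ge c>0$, and let $\psi_n\in\KK$ satisfy
$D_{\theta,\tau_n}(\psi_n)\le1$. By Lemma~\ref{l:poincare} the sequence $\psi_n$
is bounded in $L^2(M)$, and $\|X_\theta\psi_n\|\le e^{-\tau_n}$. Each of its weak
limit points has mean zero and is invariant under the flow of $X_\theta$, so it
vanishes by (M1). Hence $\int f\bar\psi_n\to0$. As the $\psi_n$ were arbitrary,
$E(\theta,\tau_n)\to0$.

By \eqref{e:interval}, the lower derivative of $\sigma$ with respect to Lebesgue
measure is zero at every such $\theta$. A set on which this lower derivative
vanishes has $\sigma$-measure zero, see \cite[Lemma 2.13]{Mat}. We conclude that
$\sigma=0$. This means that $\int f\bar\psi=0$ for all $\psi\in\KK$. Since
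$f\in L^2(M)$ was arbitrary, $\KK=\{0\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:1}]
By Lemma~\ref{l:complete} and \eqref{e:ident}, the spaces $(1-R)\HH_C$ span
$H_0^1(\Omega)$. If $C$ is horizontal or vertical, this space is trivial: an
element of $H^1_0(\Omega)$ annihilated by $\partial_{x_1}$ or by $\partial_{x_2}$
is zero.

The other cylinders come in pairs $\{C,RC\}$, with directions $\pm X_\theta$ and
$\pm X_{-\theta}$, $0<\theta<\frac\pi2$. A periodic ray makes an even number of
reflections in one period, so its two lifts to $S$ are closed leaves of the same
length. The pairs therefore correspond bijectively to the bands $B$, with
$L_C=L_B$, $h_C=h_B$ and $\theta=\theta_B$.

The projection $S\to\RR^2$ preserves orientation on one copy of $\Omega$ and
reverses it on the other. Computing the degree of its restriction to $D_y$, we
find that
\[
(1-R)\mathbf 1_{D_y}=\pm\ind(\gamma_y,\bullet)\quad\text{on }\Omega\setminus\gamma_y,
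\]
with a sign independent of $y$. Thus
$u_{B,a}=\pm L_B^{-1/2}(1-R)\psi_{C,a}$. By Lemmas \ref{l:U} and \ref{l:cyl} this
is an eigenfunction of $P$ with eigenvalue $\sin^2\theta_B$, and different bands
give orthogonal functions. Since $\psi_{C,a}$ is orthogonal to
$R\psi_{C,a}\in\HH_{RC}$, \eqref{e:norm} gives
\[
\int_\Omega|\nabla u_{B,a}|^2
=\frac1{2L_B}\int_S|\nabla(1-R)\psi_{C,a}|^2=\|a\|_{L^2}^2 .\qedhere
\]
\end{proof}

\section{Spectral measures near a typical frequency}\label{s:typical}

We now estimate the right-hand side of \eqref{e:poisson} for smooth $f$ and
$\HH'=\HH$.

\subsection{Lyapunov exponents}\label{s:lyap}

Fix $\theta$ and drop it from the notation. Let $\xi,\eta$ be the closed
$1$-forms dual to $X,Y$. The $L^2$ norm of a $1$-form on $M_\tau$ is given by
\[
\|\alpha\|_\tau^2=e^{2\tau}\|\alpha(X)\|^2+e^{-2\tau}\|\alpha(Y)\|^2 .
\]
For a cohomology class $c\in H^1(M;\RR)$, the \emph{Hodge norm} $\|c\|_\tau$ is
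the norm of its harmonic representative on $M_\tau$. It is the least norm of a
closed $L^2$ form in the class. Both norms change by at most a factor $e$ when
$\tau$ changes by at most $1$.

The forms $\xi,\eta$ are harmonic for every $\tau$, and the Hodge star preserves
their span. It therefore also preserves the complementary subspace
\[
V:=\Big\{c\in H^1(M;\RR):\ \int c\wedge\xi=\int c\wedge\eta=0\Big\}.
\]
Hence the volume which $\|\bullet\|_\tau$ defines on $V$ is the symplectic
volume. It does not depend on $\tau$.

By Eskin--Mirzakhani--Mohammadi \cite{EMM}, the closure of the
$SL(2,\RR)$-orbit of $M$ in its stratum supports a canonical ergodic invariant
probability measure $\nu$. Let $\pm\beta_1,\dots,\pm\beta_g$, where
$1=\beta_1\ge\dots\ge\beta_g\ge0$, be the Lyapunov exponents of the
Kontsevich--Zorich cocycle for $\nu$. We define
\[
\beta:=\beta_2
\]
and use the following known results.
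\begin{itemize}
\item[(L1)] (Chaika--Eskin \cite{CE}.) For almost every $\theta$ the orbit
$\tau\mapsto M_{\theta,\tau}$ equidistributes with respect to $\nu$ and satisfies
the conclusion of the Oseledets theorem. In particular, $V$ has a basis $(c_n)$
for which the limits $\lim_{\tau\to\infty}\tau^{-1}\log\|c_n\|_\tau$ exist and
are $\pm\beta_2,\dots,\pm\beta_g$.
\item[(L2)] (Forni \cite{F02}.) We have $\beta_2<1$.
\item[(L3)] (Eskin--Kontsevich--Zorich \cite[Theorem 2]{EKZ}; their regularity
hypothesis always holds by \cite{AMY}.) For an orbit closure formed by the
canonical double covers of quadratic differentials on the sphere with
singularities of orders $d_j\ge-1$,
\[
\beta_1+\dots+\beta_g=\frac14\sum_{d_j\text{ odd}}\frac1{d_j+2}.
\]
\end{itemize}
In our case the right-hand side in (L3) equals $\frac14(4+k+2l+k/3)$. So the
$k+l$ numbers $\beta_2,\dots,\beta_g$ add up to $k/3+l/2$. Together with (L2)
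this proves \eqref{e:beta}. The values $\frac13$ and $\frac12$ in genus two were
first proved by Bainbridge \cite{Ba}.

From now on $\theta\in(0,\frac\pi2)$ is as in (L1), and $\tau$ is an integer. We
write $A\lesssim B$ if $A\le e^{o(\tau)}B$ as $\tau\to\infty$. The factor
$e^{o(\tau)}$ may depend on $M$, $\theta$ and $f$, but on nothing else.

\begin{lemm}\label{l:regular}
For $0\le i,j\le\tau$, $c\in V$, and $a\in H^1(M)$ with mean zero,
\begin{equation}\label{e:regular}
\delta(j)^{-1}\lesssim1,\qquad \|a\|\lesssim\|da\|_j,\qquad
\|c\|_i\lesssim e^{\beta\tau}\|c\|_j .
\end{equation}
There are no saddle connections and no closed geodesics in the direction $X$, and
every half-orbit of $X$ which does not end in $\Sigma$ is dense.
\end{lemm}

\begin{proof}
Suppose that $\delta(\tau)\le e^{-\kappa\tau}$ for some $\kappa\in(0,1)$ and
arbitrarily large $\tau$. By the Lipschitz property,
$\delta\le e^{-\kappa\tau/2}$ on $[(1-\kappa/2)\tau,\tau]$. The orbit then spends
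a fixed proportion of its time outside any given compact set, which contradicts
equidistribution. This proves the first estimate, and the second follows from
\eqref{e:P1}.

A saddle connection in the direction $X$ would give $\delta(\tau)\le Ce^{-\tau}$,
so there is none. The absence of closed geodesics and the density of half-orbits
are standard consequences \cite{MT}.

Finally, write $c=\sum t_nc_n$. The volume spanned by the $c_n$ is constant and
their exponents add up to zero. Hadamard's inequality gives
\[
|t_n|\,\|c_n\|_j\le C\|c\|_j\prod_m\|c_m\|_j\lesssim\|c\|_j .
\]
By (L1), $\|c_n\|_i\lesssim e^{\beta|i-j|}\|c_n\|_j$, and the third estimate
follows.
\end{proof}

\subsection{The upper bound}

\begin{lemm}\label{l:upper}
Let $f\in\CIc(M\setminus\Sigma)$. If $\psi\in\HH$ and $D_\tau(\psi)\le1$, then
\[
\Big|\int_Mf\psi\Big|\lesssim e^{(\beta-1)\tau}.
\]
\end{lemm}

\begin{proof}
We may assume that $\psi$ is real. The form $\alpha:=\psi\,\eta$ is small on
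$M_\tau$ and almost closed:
\begin{equation}\label{e:alpha}
\|\alpha\|_\tau=e^{-\tau}\|\psi\|\lesssim e^{-\tau},\qquad
d\alpha=(X\psi)\,\xi\wedge\eta,\qquad\|X\psi\|\le e^{-\tau}.
\end{equation}
For each $j=0,\dots,\tau$ take its Hodge decomposition on $M_j$,
\[
\alpha=da_j+h_j+\kappa_j,\qquad\kappa_j=*\,db_j,
\]
where $h_j$ is harmonic and $a_j,b_j\in H^1(M)$ have mean zero. By
orthogonality, Stokes' formula and \eqref{e:regular},
\[
\|\kappa_j\|_j^2=\Big|\int\alpha\wedge db_j\Big|=\Big|\int b_j\,X\psi\Big|
\lesssim e^{-\tau}\|\kappa_j\|_j .
\]
Thus $\|\kappa_j\|_j\lesssim e^{-\tau}$.

We have $\alpha\wedge\eta=0$ and $\int\alpha\wedge\xi=\pm\int\psi=0$. Since
$\xi,\eta$ are harmonic on $M_j$, it follows that $[h_j]\in V$. Comparing
consecutive decompositions gives
\begin{equation}\label{e:consec}
d(a_j-a_{j+1})+h_j-h_{j+1}=\kappa_{j+1}-\kappa_j .
\end{equation}
So the class $[h_j]-[h_{j+1}]$ has Hodge norm $\lesssim e^{-\tau}$ at time $j$.
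Also $\|h_\tau\|_\tau\lesssim e^{-\tau}$ by \eqref{e:alpha}. We write $[h_i]$ as
a telescoping sum and apply the last estimate in \eqref{e:regular} to each of its
at most $\tau+1$ terms. This gives
\[
\|h_i\|_i\lesssim e^{(\beta-1)\tau},\qquad0\le i\le\tau .
\]
Now \eqref{e:consec} and \eqref{e:regular} show that
$\|a_j-a_{j+1}\|\lesssim e^{(\beta-1)\tau}$. As
$\|a_\tau\|\lesssim\|\alpha\|_\tau\lesssim e^{-\tau}$, we obtain
$\|a_0\|\lesssim e^{(\beta-1)\tau}$. Finally $\psi=\alpha(Y)$, so
\[
\int f\psi=-\int a_0\,Yf+\int f\,\big(h_0(Y)+\kappa_0(Y)\big),
\]
and each term obeys the required bound.
\end{proof}

\subsection{The lower bound}

Test functions which saturate Lemma~\ref{l:upper} come from a cohomology class
contracted at the rate $\beta$.

\begin{lemm}\label{l:lower}
There are real functions $q_\tau\in\CIc(M\setminus\Sigma)$ such that
\begin{equation}\label{e:q}
\|(e^\tau X)^m(e^{-\tau}Y)^nq_\tau\|\lesssim e^{(1-\beta)\tau},\qquad m+n\le2,
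\end{equation}
and $q_\tau$ converges in $\mathcal D'(M\setminus\Sigma)$. The distribution
\[
\mathcal D_\lambda(f):=\lim_{\tau\to\infty}\int_Mfq_\tau,\qquad
f\in\CIc(\Omega),\quad\lambda=\sin\theta,
\]
where $f$ is extended to $M$ as $e_1e_2f$, vanishes on no nonempty open subset of
$\Omega$.
\end{lemm}

\begin{proof}
1. Take $c\in V$ with $\|c\|_\tau=e^{-\beta\tau+o(\tau)}$, and let $h_\tau$ be
its harmonic representative on $M_\tau$. In this step distances refer to $M_\tau$
and $\delta=\delta(\tau)$. In the cone of radius $\delta/2$ about each point of
$\Sigma$ write $h_\tau=d\varphi$, with $\varphi$ harmonic and of mean zero. The
$L^2$ norm of $\varphi$ on the cone is at most $C\delta\|c\|_\tau$. Let $\chi$ be
a smooth function equal to $1$ on $[0,\frac18]$ and to $0$ on $[\frac14,\infty)$.
With $r$ denoting the distance to $\Sigma$, put
\[
\tilde h_\tau:=h_\tau-d\big(\chi(r/\delta)\varphi\big),\qquad
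q_\tau:=\tilde h_\tau(Y).
\]
The form $\tilde h_\tau$ represents $c$ and vanishes where $r<\delta/8$. Discs of
radius $\delta/100$ centred in $\{r\ge\delta/8\}$ are embedded, by step 1 of the
proof of Lemma~\ref{l:poincare}. We apply interior estimates on these discs to
$\varphi$ and to the coefficients of $h_\tau$, all of which are harmonic. They
show that the coefficients of $\tilde h_\tau$ in the frame
$e^\tau X,e^{-\tau}Y$, and their derivatives up to order two in this frame, are
bounded by $C\delta^{-3}\|c\|_\tau\lesssim e^{-\beta\tau}$. This gives
\eqref{e:q}, and also
\begin{equation}\label{e:ht}
\|\tilde h_\tau\|_\tau\lesssim e^{-\beta\tau},\qquad
\|\tilde h_\tau(X)\|\to0 .
\end{equation}

\smallskip\noindent
2. Write $\tilde h_\tau=h_0+dw_\tau$, where $w_\tau\in H^1(M)$ has mean zero. By
\eqref{e:ht} and \eqref{e:regular},
$\|w_{\tau+1}-w_\tau\|\lesssim e^{-\beta\tau}$. Since $\beta>0$, $w_\tau$
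converges to some $w$ in $L^2$. Therefore $q_\tau\to q:=h_0(Y)+Yw$ in
distributions, and by \eqref{e:ht}
\begin{equation}\label{e:current}
h_0+dw=q\,\eta\quad\text{on }M\setminus\Sigma .
\end{equation}
Applying $d$ gives $Xq=0$.

Since $M/\iota$ is a sphere, $\iota^*h_\tau=-h_\tau$, so the function $h_\tau(Y)$
is even. It has the same limit as $q_\tau$, because $\chi(r/\delta)\varphi\to0$
in $L^2$. Hence $q$ is even. Identifying $\Omega$ with the copy $(1,1)$, we get
$\mathcal D_\lambda=2(q-Rq)|_\Omega$.

\smallskip\noindent
3. Suppose that $q=Rq$ on a disc $W\subset\Omega$. We have $X_\theta q=0$ and
$X_{-\theta}Rq=0$, and these two vector fields are linearly independent. So $q$
equals a constant $q_0$ on $W$. By Lemma~\ref{l:regular} every point of
$M\setminus\Sigma$ is joined to $W$ by a flow box of $X$. Hence $q=q_0$ on
$M\setminus\Sigma$. Then \eqref{e:current} shows that $h_0$ and $q_0\eta$ have
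the same periods, that is, $c=q_0[\eta]$. This is impossible for
$c\in V\setminus\{0\}$.
\end{proof}

We can now describe the spectral measure of the force near $\lambda=\sin\theta$.

\begin{lemm}\label{l:mu}
Let $f\in\CIc(\Omega;\RR)$, and let $\mu$ be the spectral measure of $\sqrt P$
for $F=\Delta_\Omega^{-1}f$. Put
\begin{equation}\label{e:G}
G(\epsilon):=\int\frac{\epsilon\,d\mu(\omega)}{\epsilon^2+(\omega-\lambda)^2}.
\end{equation}
Then $G(\epsilon)\le\epsilon^{1-\beta+o(1)}$ as $\epsilon\to0$. If
$\mathcal D_\lambda(f)\ne0$, then $G(\epsilon)=\epsilon^{1-\beta+o(1)}$.
\end{lemm}

\begin{proof}
The extensions of $f$ and $F$ to $M$ are related as in Lemma~\ref{l:poisson},
which we apply with $\HH'=\HH$. Since $RF=-F$ and $RUR=U^{-1}$, the measure
$\sigma$ is invariant under $\phi\mapsto-\phi$. Up to a constant factor, $\mu$ is
its image under $\phi\mapsto|\sin\phi|$. As $0<\theta<\frac\pi2$, it follows that
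$G(\epsilon)$ is comparable to the left-hand side of \eqref{e:poisson}. It is
enough to consider $\epsilon=e^{-2\tau}$ with $\tau$ an integer, because $G$
changes by a bounded factor when $\epsilon$ does.

The upper bound is now Lemma~\ref{l:upper}. For the lower bound we use as a test
function the even part of $q_\tau$, with its mean subtracted. This operation does
not change $\int fq_\tau$ and does not increase $D_\tau$. By \eqref{e:q},
\[
G(e^{-2\tau})\ge c\,\frac{|\mathcal D_\lambda(f)+o(1)|^2}{D_\tau(q_\tau)}
\ge e^{-2(1-\beta)\tau-o(\tau)} .\qedhere
\]
\end{proof}

\section{An asymptotic result}

The passage from Poisson integrals to the time evolution is elementary.

\begin{lemm}\label{l:tauber}
Let $\mu$ be a finite measure on $[0,1]$ and let $\lambda,\beta\in(0,1)$. Define
$G$ by \eqref{e:G}, and put
\[
m(\epsilon):=\mu([\lambda-\epsilon,\lambda+\epsilon]),\qquad
J(t):=\int\frac{\sin^2(t(\omega-\lambda)/2)}{(\omega-\lambda)^2}\,d\mu(\omega).
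\]
If $G(\epsilon)\le\epsilon^{1-\beta+o(1)}$, then
$m(\epsilon)\le\epsilon^{2-\beta+o(1)}$ and $J(t)\le t^{\beta+o(1)}$. If
$G(\epsilon)=\epsilon^{1-\beta+o(1)}$, then $J(t)=t^{\beta+o(1)}$.
\end{lemm}

\begin{proof}
Comparison of the kernels gives
\begin{equation}\label{e:kernels}
m(\epsilon)\le2\epsilon G(\epsilon),\qquad ct^2m(1/t)\le J(t)\le CtG(1/t),
\end{equation}
which proves the upper bounds. For the lower bound fix $\kappa>0$ and put
$\epsilon'=\epsilon^{1+\kappa}$. We split the integral for $G(\epsilon')$ at
$|\omega-\lambda|=\epsilon$ and estimate the outer part dyadically, using the
upper bound on $m$:
\[
G(\epsilon')\le m(\epsilon)/\epsilon'+\epsilon'\,\epsilon^{-\beta-o(1)} .
\]
Since $\beta\kappa>0$, the last term is negligible compared to
$G(\epsilon')=(\epsilon')^{1-\beta+o(1)}$. Thus
$m(\epsilon)\ge\epsilon^{(1+\kappa)(2-\beta)+o(1)}$. We let $\kappa\to0$ and use
\eqref{e:kernels}.
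\end{proof}

\section{Proof of Theorem \ref{t:2}}

The bounds \eqref{e:beta} were proved in \S\ref{s:lyap}. Let
$\lambda=\sin\theta$ with $\theta$ as in \S\ref{s:typical}. These frequencies
have full measure in $(0,1)$. By Theorem~\ref{t:1} and Lemma~\ref{l:regular},
$\lambda^2$ is not an eigenvalue of $P$. We take $\mathcal D_\lambda$ from
Lemma~\ref{l:lower}.

\subsection{Growth of the energy}

Duhamel's formula for $\partial_tu+i\sqrt Pu$ gives
\[
\mathcal E(t)=\int\Big|\int_0^te^{-it'\omega}\cos\lambda t'\,dt'\Big|^2d\mu(\omega).
\]
For $\omega\in[0,1]$ the inner integral differs from
$\frac12\int_0^te^{-it'(\omega-\lambda)}dt'$ by at most $1/\lambda$. Therefore
$\mathcal E(t)^{1/2}=J(t)^{1/2}+\mathcal O(1)$. Both statements about
$\mathcal E(t)$ follow from Lemmas \ref{l:mu} and \ref{l:tauber}.

\subsection{Existence of the profile}

For $j\ge0$ let $\Pi_j$ be the spectral projector of $\sqrt P$ for the set
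$2^{-j-1}<|\omega-\lambda|\le2^{-j}$, so that $\sum_j\Pi_j=I$. Let $v$ be in the
range of $\Pi_j$, and let $v_+\in\HH$ be its part with $\Theta$-spectrum in
$(0,\frac\pi2)$. Since $0$ and $1$ are not eigenvalues of $P$, we have
$v=v_+-Rv_+$. The spectrum of $v_+$ lies within $C2^{-j}$ of $\theta$. Choose
$\tau$ so that $e^{-2\tau}$ is comparable to $2^{-j}$. Then \eqref{e:XY} gives
$D_\tau(v_+)\le C2^{-j}\|v\|_\HH^2$, and \eqref{e:regular} gives
$\|v\|\le2^{-j/2+o(j)}\|v\|_\HH$. By interpolation,
\[
\|v\|_{H^s_\Omega}\le2^{-j(1-s)/2+o(j)}\|v\|_{H^1_0},\qquad0\le s\le1 .
\]

Put $u_j:=(P-\lambda^2)^{-1}\Pi_jF$. The bound on $m$ in Lemma~\ref{l:tauber}
shows that $\|u_j\|_{H_0^1}\le2^{j\beta/2+o(j)}$. Hence
\[
\sup_t\|\cos(t\sqrt P)u_j\|_{H^s_\Omega}\le2^{-j(1-\beta-s)/2+o(j)} .
\]
For $s<1-\beta$ the series
\[
u_\infty:=\sum_ju_j,\qquad b(t):=-\sum_j\cos(t\sqrt P)u_j
\]
therefore converge in $H^s_\Omega$, uniformly in $t$. By \eqref{e:sol},
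$u(t)=u_\infty\cos\lambda t+b(t)$. By Theorem~\ref{t:1} each term of $b$ is
almost periodic with values in $H^1_0(\Omega)$, with no component at the
frequency $\lambda$. Uniform convergence transfers these properties to $b$. This
proves part (1).

\subsection{Singularities of the profile}

Assume that $\mathcal D_\lambda(f)\ne0$. For $v\in H^1_0(\Omega)$, extended to
$M$, Lemma~\ref{l:U} gives
\[
\Delta(P-\lambda^2)v=(\partial_2^2-\lambda^2\Delta)v=X_\theta X_{-\theta}v
\quad\text{on }M\setminus\Sigma .
\]
We apply this to the partial sums of $\sum u_j$ and pass to the limit, obtaining
\begin{equation}\label{e:stationary}
X_\theta X_{-\theta}u_\infty=f\quad\text{on }M\setminus\Sigma .
\end{equation}
Consider the linear functionals
\[
\Lambda_\tau(v):=\int_Mv\,X_{-\theta}X_\theta q_\tau .
\]
By \eqref{e:stationary},
$\Lambda_\tau(u_\infty)=\int fq_\tau\to\mathcal D_\lambda(f)\neq0$. On the other
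hand, \eqref{e:q} gives
\[
\|X_{-\theta}X_\theta q_\tau\|\lesssim e^{(1-\beta)\tau},\qquad
\|X_\theta q_\tau\|\lesssim e^{-\beta\tau}.
\]
These two quantities bound the norm of $\Lambda_\tau$ on $L^2(\Omega)$ and on
$H^1_0(\Omega)$ respectively. By interpolation its norm on $H^s_\Omega$ is
$\lesssim e^{(1-\beta-s)\tau}$, which tends to zero for $s>1-\beta$. Hence
$u_\infty\notin H^s_\Omega$ for such $s$.

Finally, suppose that $\nabla u_\infty\in L^2(W)$ for a nonempty open set $W$.
Then $v:=X_{-\theta}u_\infty$ is square integrable on $W$ and solves
$X_\theta v=f$. Integrating this equation along flow boxes which meet $W$, we
find that $v\in L^2_{\rm loc}(M\setminus\Sigma)$. Fix a segment in $W$
transversal to $X_\theta$. The flow is minimal, so up to a null set $M$ is a
finite union of first return rectangles over this segment \cite{MT}. Integrating
along these rectangles shows that $v\in L^2(M)$. But then
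\[
\mathcal D_\lambda(f)=-\lim_{\tau\to\infty}\int_Mv\,X_\theta q_\tau=0,
\]
a contradiction. This proves part (2). \qed

\end{document}
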